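\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{mydef}{Definition}[section]
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{cor}[mydef]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[mydef]{Remark}
\newtheorem*{notations}{Notations}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\title{Hodge cycles near an algebraic point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a smooth projective family over $\Qb$, with a base of any dimension, and an algebraic point $c$ of the base. We prove that only finitely many Mumford-Tate groups occur at the points $s$ of bounded degree within distance $H(s)^{-\varepsilon}$ of $c$. For all but finitely many of these points, every Hodge cycle at $s$ deforms, as a Hodge cycle, to $c$. Deligne's conjecture that Hodge cycles are absolute Hodge therefore propagates from $c$ to $s$. For instance, it holds for all powers of the hypersurface $N\sum x_i^D+G=0$ whenever $N$ is a large integer and $G$ has integer coefficients of size at most $N^{1-\varepsilon}$. A variant at the boundary gives a non-density theorem for Hodge loci over a torus.
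\end{abstract}

\section*{Introduction}

Let $f:X\to S$ be a smooth projective morphism over $\Qb\subset\C$ with fibers of positive dimension, where $S$ is smooth, irreducible and quasi-projective. Put $\V=\bigoplus_k R^kf^{an}_*\Q$, and write $G_s\subset GL(\V_s)$ for the Mumford-Tate group at $s$. Its invariant tensors account for all Hodge cycles on all powers of $X_s$.

Deligne conjectured that these cycles are absolute Hodge, and proved it for abelian varieties \cite{Del82}. Beyond abelian motives, the known approaches need the cycle to move. Voisin \cite{Voi07} and Klingler-Otwinowska-Urbanik \cite{KOU} obtain arithmetic properties of a special subvariety from its monodromy. Kreutz \cite{Kre21} conjectures that every special subvariety is \emph{dR-absolutely special}, that is, cut out by de Rham absolute Hodge cycles, and proves this under the monodromy condition of \cite{KOU}. He also reduces both his conjecture and Deligne's to special points, where there is no monodromy to use.

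We show that a Diophantine condition on the point forces its Hodge cycles to move. Fix a projective embedding of $S$, with logarithmic Weil height $h=\log H$ and Fubini-Study distance $\mathrm{dist}$. Fix $c\in S(\Qb)$ and a small ball $\Delta\subset S^{an}$ around $c$. Parallel transport in $\Delta$ makes each $G_s$, $s\in\Delta$, a subgroup of $GL(\V_c)$.

\begin{mydef}
For $d\ge1$ and $\varepsilon>0$ we set
$$\Sigma=\Sigma(c,d,\varepsilon):=\left\{s\in S(\Qb)\cap\Delta \;:\; [\Q(s):\Q]\le d,\ \mathrm{dist}(s,c)\le H(s)^{-\varepsilon}\right\}.$$
\end{mydef}

This set can be large. If $S$ is open in $\mathbb{P}^n$, $c$ is real and $\varepsilon<1$, it is Zariski dense and contains $\gg T^{n+1-n\varepsilon}$ of the $O(T^{n+1})$ rational points with $H\le T$.

\begin{thm}[see Theorem \ref{main}]\label{intromain}
Only finitely many subgroups $G_s\subset GL(\V_c)$ occur for $s\in\Sigma$. All but finitely many $s\in\Sigma$ satisfy $G_c\subset G_s$ and are Hodge generic in one of finitely many special subvarieties passing through $c$.
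\end{thm}

There is no hypothesis on the monodromy, the Hodge numbers or the fiber $X_c$. It follows that the Hodge locus meets $\Sigma$ in a set which is not Zariski dense in $S$, and which is finite if $c$ is Hodge generic. Also, $\Sigma$ contains only finitely many special points. Since the theorem describes the points of $\Sigma$ inside the Hodge locus as well, it gives a form of Deligne's Principle B in which proximity replaces the assumption that the cycle extends over a connected base.

\begin{thm}[see Theorem \ref{principleB}]
Suppose that all Hodge cycles on the powers of $X_c$ are absolute Hodge. Then the same holds for $X_s$, for all but finitely many $s\in\Sigma$, and the special subvarieties in Theorem \ref{intromain} are dR-absolutely special. One may replace ``absolute Hodge'' by ``dR-absolute Hodge'', or by ``motivated'' in the sense of \cite{And96}.
\end{thm}

\begin{cor}[see Corollary \ref{fermat}]
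Let $k\ge1$, $D\ge2$ and $\varepsilon>0$. For every sufficiently large integer $N$ and every form $G\in\Z[x_0,\dots,x_{k+1}]$ of degree $D$ with coefficients of absolute value at most $N^{1-\varepsilon}$, all Hodge cycles on all powers of the hypersurface
$$N(x_0^D+\dots+x_{k+1}^D)+G=0$$
are absolute Hodge.
\end{cor}

No genericity is required of $G$. The method also works when $c$ lies at infinity, at the cost of one equation for each boundary component through $c$.

\begin{thm}[see Theorem \ref{torus}]
Let $S$ be open in $\mathbb{G}_m^n$ and let $\mathbb{W}=R^{2p}_{prim}f^{an}_*\Q$. Suppose that the algebraic monodromy group of $\mathbb{W}$ is the full special orthogonal group and that $F^{p+1}\mathbb{W}$ has rank greater than $n$. There is a finite set of non-trivial characters $\chi$ of $\mathbb{G}_m^n$ such that, for all $d$ and $\varepsilon>0$, the points $s$ of degree at most $d$ with
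$$\big|\log|\chi(s)|\big|\ge\varepsilon h(s)\quad\text{for all these }\chi$$
at which $\mathbb{W}_s$ has a non-zero Hodge class are not Zariski dense.
\end{thm}

For integer points, the condition only removes thin cones around finitely many hyperplanes in logarithmic coordinates. The theorem applies to all hypersurfaces of even dimension at least four and large degree (Corollary \ref{hyp}). For this range of points it confirms the non-density predicted by the Zilber-Pink conjecture of \cite{BKU}. We also give an application to $\Qb$-bialgebraic points (Theorem \ref{bialg}).

The closest earlier work is that of Baldi-Binyamini-Urbanik \cite{BBU}. Using the height estimates of Bombieri \cite{Bom81} and Andr\'e \cite{And89}, they study relations among solutions of G-operators. They prove that Hodge generic algebraic points are analytically dense, also for mixed variations, with quantitative estimates when $S$ is a curve. Theorem \ref{intromain} is a finiteness statement, holds in every dimension, and controls the cycles at the points which are not Hodge generic. G-functions also give height bounds for abelian varieties with extra endomorphisms, as in \cite{And89}, \cite{DO} and \cite{Ope26}. There the cycles are known to be algebraic and yield relations at many places. An arbitrary Hodge cycle yields a relation at one place only, and this relation involves the periods of $X_c$, about which nothing is known.

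We eliminate these periods by using $m$ points of $\Sigma$ at once, with rapidly increasing heights, as in Roth's theorem. The auxiliary polynomial and the Wronskian argument come from the method of Siegel and Shidlovskii, as applied to G-functions by Galochkin and Bombieri (see \cite{And89}). The coefficients of the relation are treated as variables, so that their height, which is uncontrolled, plays no role. Coordinates of cycles are also used as variables in \cite{Ope26}. The final contradiction comes from Faltings' product theorem \cite{Fal91}. In dimension greater than one this theorem produces subvarieties of small height which vary with the point. We handle them with an ultrapower, in the spirit of Robinson-Roquette \cite{RR} and of Vojta's moving targets \cite{Voj}.

\begin{rem}
The conjectures of Deligne and Kreutz remain open in general. Our results say nothing about points far from $c$, points of unbounded degree or transcendental points. As in Roth's theorem, the exceptional sets are not effective.
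\end{rem}

\begin{notations}
We write $\|x\|$ for the maximum norm of a vector, and $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial. The degree of a closed subset of affine space is the sum of the degrees of its irreducible components. Liouville's inequality is the bound $|\log|a||\le[\Q(a):\Q]\,h(a)$ for $a\in\Qb^\times$. Orbits of algebraic groups are orbits of their complex points.
\end{notations}

\section{Variations of Hodge structure and G-series}

This section collects the facts about monodromy and about the arithmetic of the Gauss-Manin connection that we need.

\subsection{Monodromy}

Let $Z\subset S$ be closed and irreducible, and let $z$ be a smooth point of $Z$. The algebraic monodromy group $H_Z\subset GL(\V_z)$ is the identity component of the Zariski closure of the monodromy of the smooth locus $Z^{sm}$. The generic Mumford-Tate group $G_Z$ is also formed over $Z^{sm}$. At a singular point these groups depend on the choice of a branch. The group $H_Z$ is semisimple and normal in $G_Z$, and the Hodge structures on $\V_z$ obtained by parallel transport in $Z^{sm}$ lie in a single $H_Z(\mathbb{R})$-orbit (\cite{And92}, Theorem 1, and \cite{KO}, Lemma 4.12).

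The Lie algebra of $G_z$ is a Hodge substructure of $\mathrm{End}(\V_z)$. It is therefore the image of a projector $\alpha\in\mathrm{End}(\mathrm{End}(\V_z))$ which is a Hodge tensor.

\begin{lem}\label{generic}
If $H_Z\alpha\subset F^0$, then $G_z=G_Z$.
\end{lem}
\begin{proof}
The span of $H_Z\alpha$ is defined over $\Q$, has weight zero and lies in $F^0$. Hence it has type $(0,0)$, and the polarization is definite on it. The integral monodromy transformations lying in $H_Z$ thus act on it through a finite group. They are Zariski dense in the connected group $H_Z$, so $H_Z$ fixes $\alpha$ and normalizes $G_z$. Every Hodge structure in the $H_Z(\mathbb{R})$-orbit of the one at $z$ then factors through $G_z$, which gives $G_Z\subset G_z$.
\end{proof}

\subsection{Charts}\label{charts}

Until the end of Section \ref{approx} we work in the following situation, which we call a \emph{chart}. The family is defined over a number field $K\subset\C$, and
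$$U=\{Q\ne0\}\subset\A^n,\qquad S=U\setminus\{x_1\cdots x_\ell=0\},$$
where $Q\in K[x_1,\dots,x_n]$, $Q(0)\ne0$ and $0\le\ell\le n$. The monodromy around $x_j=0$ is unipotent for $j\le\ell$. When $\ell=0$, the origin lies in $S$.

Let $\mathcal{V}$ be the de Rham bundle of $\V$, and let $\cE$ be a finite direct sum of connections $\mathcal{V}^{\otimes a}\otimes\mathcal{V}^{\vee\otimes b}$. By Poincar\'e duality and the K\"unneth formula, $\cE$ and its dual are again Gauss-Manin connections of smooth projective families. Shrinking $U$, we may assume that the canonical extension of $\cE$ to $U$ \cite{Del70} is free, say of rank $r$. Then $\nabla_j=\partial/\partial x_j-A_j$ with $A_j\in M_r(\cO(S))$. The matrices $x_jA_j$ are regular on $U$. Their values $N_j$ at $0$ are nilpotent, commute, and vanish for $j>\ell$. Near $0$ there is a fundamental matrix of flat sections
$$\Psi(x)\,x^N,\qquad x^N=\exp\Big(\sum_{j\le\ell}N_j\log x_j\Big),$$
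where $\Psi\in GL_r(K[[x]])$ is convergent and $\Psi(0)=1$. We put $\cN=\exp(\sum_j\C N_j)$. This algebraic group is defined over $K$ and has dimension at most $\ell$. The group $H_Z$ acts on the fiber $\cE_z=\C^r$.

\begin{lem}\label{orbits}
Let $Z\subset S$ be closed, irreducible and defined over $\Qb$, with $0$ in its closure. Assume that $\ell=0$ or $Z=S$. For $z\in Z^{sm}(\Qb)$ close to $0$ and $g\in\Qb^r$, put
$$O(z,g)=\Psi(z)^{-1}H_Z\,g\subset\C^r.$$
These sets are stable under $\cN$. They are fibers of one constructible family defined over $\Qb$, at algebraic parameters whose degree is bounded in terms of $[K(z,g):K]$.
\end{lem}
\begin{proof}
If $Z=S$, then $H_Z$ contains the Zariski closure $\Psi(z)\cN\Psi(z)^{-1}$ of the local monodromy. If $\ell=0$, then $\cN$ is trivial. This proves stability.

Normalize the closure of $Z$ in $U$, and let $Z'$ be the finite \'etale cover of the normalization on which the Zariski closure of the monodromy becomes connected. There is no ramification along $x_j=0$, because unipotent elements lie in the identity component. The reductive group $H_Z$ is the stabilizer of its invariants in finitely many tensor spaces. These invariants are the values of global flat sections over $Z'$, which are algebraic by regularity of the connection and normality of $Z'$. The formation of algebraic flat sections commutes with extension of the ground field, so we may choose a basis $v_1,\dots,v_a$ defined over $\Qb$. Consider the family
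$$\{pg \;:\; p\in GL_r(\C),\ p\,v_i(z')=v_i(c')\text{ for all }i\},\qquad (c',z',g)\in Z'\times Z'\times\A^r.$$
If $z$ is close to $0$, a lift $z'$ lies in a small connected neighborhood of a point $c'$ above $0$. There $v_i(z')=\Psi(z)v_i(c')$. So $p$ runs through $\Psi(z)^{-1}H_Z$, and the fiber at $(c',z',g)$ is $O(z,g)$.
\end{proof}

\subsection{G-series}

We need a version of the G-function condition that can be specialized.

\begin{mydef}\label{Gseries}
Let $\mathcal{R}$ be a $\Q$-algebra. A series $\sum a_\alpha\tau^\alpha$ over $\mathcal{R}$ in finitely many variables is a \emph{G-series} if there are a finite tuple $u$ in $\mathcal{R}$, a constant $C$ and polynomials $p_\alpha$ over $\Q$ such that
$$a_\alpha=p_\alpha(u),\qquad \deg p_\alpha\le C(|\alpha|+1),\qquad \|p_\alpha\|\le C^{|\alpha|+1},$$
and such that, for each $T$, the $p_\alpha$ with $|\alpha|\le T$ have a common denominator at most $C^{T+1}$. It is \emph{integral} if the $p_\alpha$ can be chosen over $\Z$.
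\end{mydef}

The first part of the next lemma is a form of Eisenstein's theorem.

\begin{lem}\label{eisenstein}
\begin{enumerate}[(i)]
\item Let $\varphi\in\mathcal{R}[\tau,z]$ satisfy $\varphi(0,0)=\partial_z\varphi(0,0)=0$. The solution of $z=\varphi(\tau,z)$ with $z(0)=0$ is an integral G-series.
\item Substituting integral G-series without constant term into a G-series gives a G-series.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), let $u$ be the tuple of non-zero coefficients of $\varphi$. By induction the coefficient of $\tau^\alpha$ is a polynomial $p_\alpha(u)$ of degree at most $2|\alpha|-1$ with non-negative integer coefficients. Thus $\|p_\alpha\|$ is the coefficient of $\tau^\alpha$ in the solution for $u=(1,\dots,1)$, which converges.

For (ii), consider $\sum_\beta a_\beta z(\tau)^\beta$. Its coefficient of $\tau^\alpha$ is a sum of $e^{O(|\alpha|)}$ terms. Each is the product of some $a_\beta$ with $|\beta|\le|\alpha|$ and of coefficients of the $z_j$ whose multi-indices are non-zero and add up to $\alpha$. The three bounds follow.
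\end{proof}

Define $A_\alpha\in M_r(\cO(S))$ by requiring $\partial^\alpha y/\alpha!=A_\alpha y$ for all flat $y$. The following property of Gauss-Manin connections is known (see \cite{And89}, \cite{AB}). We recall a proof of the form that we use.

\begin{prop}\label{GM}
The entries of $\sum A_\alpha\xi^\alpha$ are G-series over $\cO(S)$. The entries of $\Psi$ are G-series over $K$.
\end{prop}
\begin{proof}
Put $\mu_T=\mathrm{lcm}(1,\dots,T)\le3^T$. For a finite place $v$ of $K$, give $K(x)$ the Gauss norm. For all but finitely many $v$ we have $|A_j|_v\le1$, and $\cE$ and $\cE^\vee$ define convergent isocrystals (\cite{Ogu}, \S3). So their solutions at the generic point converge on the open unit polydisc. The Dwork-Robba bound in the variable $x_j$ (\cite{DGS}, IV.3) and the Leibniz rule then give, on $\cE$ and on $\cE^\vee$, the bound
\begin{equation}\label{DR}
|\nabla_j^a/a!|_v\le|\mu_T|_v^{-(r-1)}\qquad(a\le T)
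\end{equation}
for the operator norm.

Choose $Q_1\in\cO_K[x]$, invertible on $S$, such that all $Q_1A_j$ have entries in $\cO_K[x]$. The recursion for $A_\alpha$ shows that the entries of $Q_1^{|\alpha|}A_\alpha$ lie in $\alpha!^{-1}\cO_K[x]$, have degree $O(|\alpha|)$, and have coefficients of size $e^{O(|\alpha|)}$ at every infinite place. By (\ref{DR}), there is an integer $b$ such that $b^T\mu_T^{n(r-1)}$ is a common denominator for $|\alpha|\le T$. The first claim follows, with $u$ consisting of $x$, $Q_1^{-1}$ and a $\Z$-basis of $\cO_K$.

For the second claim, let $\theta_j=x_j\nabla_j$. It acts on the space $\Psi x^\alpha K^r$ as $\alpha_j-N_j$. On this space the operator
$$b_j=\sum_{a=0}^T(-1)^a\frac{x_j^a\nabla_j^a}{a!}=\binom{T-\theta_j}{T}$$
is unipotent if $\alpha_j=0$ and nilpotent if $1\le\alpha_j\le T$. Hence $\prod_j\big(1-(1-b_j^r)^r\big)$ sends a constant vector $y$ to an element of $\cO(U)^r$ which agrees with $\Psi y$ in degrees at most $T$. For all but finitely many $v$, the Taylor coefficients of an element of $\cO(U)$ at $0$ are bounded by its Gauss norm. By (\ref{DR}), multiplication by $\mu_T^{nr^3}$ makes the coefficients of $\Psi$ of degree at most $T$ integral at these places. At each remaining finite place the $\theta_j$ are bounded operators on a small polydisc, so the same formula shows that the coefficients of $\Psi$ grow at most geometrically. At the infinite places this holds because $\Psi$ converges.
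\end{proof}

\section{Approximating sequences}\label{approx}

We keep the chart and the connection $\cE$ of \S\ref{charts}. The aim of this section is Theorem \ref{linear}, which contains all the Diophantine input of the paper.

\subsection{Definition and statements}

\begin{mydef}
A sequence $(s_\nu)$ in $S(\Qb)\setminus\{0\}$ is \emph{approximating} if its terms have bounded degree and
$$\lambda_\nu:=-\log\|s_\nu\|\to\infty,\qquad h(s_\nu)=O(\lambda_\nu).$$
It is \emph{generic} in a closed irreducible $Z\subset S$ if it lies in $Z^{sm}$ and each strict closed subset of $Z$ contains only finitely many of its terms.
\end{mydef}

Every approximating sequence has a subsequence which is generic in some $Z$ defined over $\Qb$: take a minimal closed subset containing infinitely many terms.

For the rest of the section, $(s_\nu)$ is approximating and generic in $Z$, and we assume that $\ell=0$ or $Z=S$. We also fix vectors $g_\nu\in\cE_{s_\nu}=\Qb^r$ of bounded degree. \emph{Their heights are arbitrary.}

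\begin{thm}\label{linear}
Let $\Pi\subset\C^r$ be any complex linear subspace. Suppose that, for some choice of the logarithms, $g_\nu$ lies in $\Pi_\nu:=\Psi(s_\nu)s_\nu^N\,\Pi$ for every $\nu$. Then for all large $\nu$, the intersection $H_Zg_\nu\cap\Pi_\nu$ has codimension at most $\ell$ in $H_Zg_\nu$. In particular, $H_Zg_\nu\subset\Pi_\nu$ if $\ell=0$.
\end{thm}

We deduce it from an independence statement for the vectors $w_\nu:=\Psi(s_\nu)^{-1}g_\nu\in\C^r$.

\begin{prop}\label{indep}
Suppose that all orbits $H_Zg_\nu$ have the same dimension $e\ge1$. For all $m\ge2$ and $\delta\ge1$ there are indices $\nu_1,\dots,\nu_m$ such that $(w_{\nu_1},\dots,w_{\nu_m})$ lies on no closed subset $B\subset\A^{rm}$ which is defined over $K$, is stable under $\cN^m$, and has dimension less than $me$ and degree at most $\delta$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{linear}]
Suppose the theorem is false. Passing to a subsequence, we may assume that its conclusion fails for every $\nu$, that $e=\dim H_Zg_\nu$ is constant, and that Lemma \ref{orbits} applies to $O_\nu:=O(s_\nu,g_\nu)$. Then $e>\ell$. As $O_\nu$ is stable under $\cN$, we have
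$$w_\nu\in\cN\cdot(O_\nu\cap\Pi),\qquad \dim(O_\nu\cap\Pi)<e-\ell.$$
Let $\mathrm{Gr}$ be the Grassmannian containing $\Pi$, and put $m=\dim\mathrm{Gr}+2$. Given any $\nu_1,\dots,\nu_m$, let $B$ be the Zariski closure of
$$\bigcup_{\Pi'}\ \prod_{i=1}^m\cN\cdot(O_{\nu_i}\cap\Pi'),$$
where $\Pi'$ runs through the points of $\mathrm{Gr}$ with $\dim(O_{\nu_i}\cap\Pi')<e-\ell$ for all $i$. Then $B$ contains $(w_{\nu_1},\dots,w_{\nu_m})$, is stable under $\cN^m$, and satisfies
$$\dim B\le m(e-1)+\dim\mathrm{Gr}<me.$$
The subspace $\Pi$ does not enter the definition of $B$. By Lemma \ref{orbits}, the displayed union is a fiber of one constructible family over $\Qb$, at a parameter of bounded degree. So the degree of $B$ and the degree of its field of definition are bounded independently of the $\nu_i$. The union of the conjugates of $B$ over $K$ now contradicts Proposition \ref{indep}.
\end{proof}

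\subsection{A subvariety of small height}\label{small}

We now assume the hypothesis of Proposition \ref{indep}. Fix a non-principal ultrafilter on the indices. The words ``almost all'' and the symbol $\lim$ refer to it. Let $\K$ be the field of sequences $(a_\nu)$ of algebraic numbers of bounded degree with $h(a_\nu)=O(\lambda_\nu)$, modulo equality for almost all $\nu$. Let
$$\K_0=\{a\in\K \;:\; \lim h(a_\nu)/\lambda_\nu=0\}.$$
This is a subfield containing $\Qb$. It is algebraically closed, by the usual bound for the height of a root of a polynomial.

A finitely generated $\Qb$-subalgebra $\mathcal{R}\subset\K$ is finitely presented. Choosing representatives of generators therefore defines homomorphisms $\mathcal{R}\to\Qb$, $a\mapsto a_\nu$, for almost all $\nu$. The corresponding points of $\mathrm{Spec}\,\mathcal{R}$ lie in any given dense open subset for almost all $\nu$. We use these homomorphisms to specialize varieties and G-series.

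The sequence $(s_\nu)$ is a point $s\in S(\K)$. Let $Y\subset\A^n_{\K_0}$ be the integral subvariety defined by all polynomials over $\K_0$ that vanish at $s$, and put $q=\dim Y$.

\begin{lem}\label{origin}
The variety $Y$ contains $0$. In particular $q\ge1$.
\end{lem}
\begin{proof}
If $P\in\K_0[x]$ vanishes at $s$, then $|P_\nu(0)|=|P_\nu(0)-P_\nu(s_\nu)|\le e^{-\lambda_\nu/2}$ for almost all $\nu$. Since $P(0)\in\K_0$, Liouville's inequality gives $P(0)=0$. As $s\ne0$, the variety $Y$ is not a point.
\end{proof}

Choose linear forms $t=(t^{(1)},\dots,t^{(q)})$ in $x$, with integer coefficients, which make $Y$ finite over $\A^q$. Let $F_j(t,x_j)\in\K_0[t][x_j]$ be the monic minimal polynomial of $x_j$. Taylor expansion in $t$ at the generic point $s$ gives a tuple $x(\tau)\in\K[[\tau]]^n$ which satisfies the equations of $Y$, with
$$x(0)=s,\qquad t(x(\tau))=t(s)+\tau.$$
Since $\partial F_j/\partial x_j$ does not vanish at $s$, Lemma \ref{eisenstein}(i) shows that the entries of $x(\tau)$ are integral G-series. By Lemma \ref{eisenstein}(ii) and Proposition \ref{GM}, the entries of
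$$\Xi(\tau)=\sum_\alpha A_\alpha(s)\,(x(\tau)-s)^\alpha$$
are G-series over $\K$. We fix one tuple $u$ in $\K$, containing the entries of $t(s)$, which serves for all these series in Definition \ref{Gseries}.

Now specialize. For almost all $\nu$, the variety $Y_\nu$ is geometrically integral of dimension $q$ and lies in the closure of $Z$. The map $t:Y_\nu\to\A^q$ is finite of bounded degree and \'etale at $s_\nu$, with local inverse $x_\nu(\tau)$. The series
$$g_\nu(\tau):=\Xi_\nu(\tau)\,g_\nu$$
is the flat section along $Y_\nu$ with value $g_\nu$ at $s_\nu$.

\begin{lem}\label{trdeg}
For almost all $\nu$, some $e$ of the coordinates of $g_\nu(\tau)$ are algebraically independent over $\C(\tau)$.
\end{lem}
\begin{proof}
We first show that $Y_\nu\cap S$ has algebraic monodromy group $H_Z$. Choose a resolution of $Y\cap U_{\K_0}$ and, by Lemma \ref{origin}, a $\K_0$-point of it above $0$. Spread these out over a smooth irreducible $\Qb$-variety $\mathcal{B}$ with $\cO(\mathcal{B})\subset\K_0$. We obtain a smooth morphism $\mathcal{Y}\to\mathcal{B}$ with irreducible fibers, a section $\sigma$, and a morphism $\pi:\mathcal{Y}\to U$ with $\pi\circ\sigma=0$. Put $\mathcal{Y}^\circ=\pi^{-1}(S)$. After shrinking $\mathcal{B}$, the map $\mathcal{Y}^\circ\to\mathcal{B}$ is a topological fiber bundle (\cite{Ver}, Corollaire 5.1). For almost all $\nu$, one of its fibers maps birationally to $Y_\nu$. Since $(s_\nu)$ is generic in $Z$, the map $\mathcal{Y}^\circ\to Z$ is dominant. So the algebraic monodromy group of $\mathcal{Y}^\circ$ is $H_Z$.

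Take the inverse image under $\pi$ of a small polydisc around $0$, and let $\Omega$ be its connected component containing $\sigma(\mathcal{B})$. Both maps
$$\pi_1(\Omega\cap\mathcal{Y}^\circ)\to\pi_1(\Omega)\to\pi_1(\mathcal{B})$$
are surjective. Hence $\pi_1(\mathcal{Y}^\circ)$ is generated by the image of the fundamental group of a fiber, which is normal, and the image of $\pi_1(\Omega\cap\mathcal{Y}^\circ)$. The latter acts on $\V$ through the local monodromy at $0$, which is commutative. Thus the Zariski closure of the monodromy of $\mathcal{Y}^\circ$ is commutative modulo that of a fiber. Since $H_Z$ is semisimple, every fiber has algebraic monodromy group $H_Z$.

Over a smooth open subset of $Y_\nu\cap Z^{sm}$ containing $s_\nu$, the Zariski closure of the graph of $g_\nu(\tau)$ contains all analytic continuations of this graph. Its fibers therefore have dimension at least $\dim H_Zg_\nu=e$, and the lemma follows.
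\end{proof}

\begin{lem}\label{gap}
For every $\gamma\ge1$ there is $\eta_0>0$ such that, for almost all $\nu$, no non-zero $P\in\Z[t]$ with $\deg P\le\gamma$ and $\log\|P\|\le\eta_0\lambda_\nu$ vanishes at $t(s_\nu)$.
\end{lem}
\begin{proof}
Otherwise, for almost all $\nu$, choose a non-zero $P_\nu\in\Z[t]$ of degree at most $\gamma$ vanishing at $t(s_\nu)$, with $\|P_\nu\|$ minimal. Then $\lim\log\|P_\nu\|/\lambda_\nu=0$. So $(P_\nu)$ is a non-zero polynomial over $\K_0$ vanishing at $t(s)$. But the entries of $t(s)$ are algebraically independent over $\K_0$.
\end{proof}

\subsection{Proof of Proposition \ref{indep}}

Let $t_1,\dots,t_m$ be blocks of $q$ variables each. The \emph{index} of a polynomial at $a=(a_1,\dots,a_m)$ with respect to $(d_1,\dots,d_m)$ is the minimum of $\sum|\alpha_i|/d_i$ over the monomials $(t-a)^\alpha$ in its Taylor expansion. We use the following form of the product theorem.

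\begin{thm}[\cite{Fal91}, Theorems 3.1 and 3.3; \cite{Eve}, Corollary in \S1]\label{product}
Given $m\ge2$, $q\ge1$ and $\sigma>0$, there is $\gamma\ge1$ with the following property. Let $d_1,\dots,d_m$ be positive integers with $d_i\ge\gamma d_{i+1}$. Let $G\in\Z[t_1,\dots,t_m]$ be non-zero, of degree at most $d_i$ in $t_i$, and of index at least $\sigma$ at $a\in(\Qb^q)^m$. Then for some $i$ there is a non-zero $G'\in\Z[t_i]$ with
$$G'(a_i)=0,\qquad \deg G'\le\gamma,\qquad d_i\log\|G'\|\le\gamma\,(\log\|G\|+d_1+\dots+d_m).$$
\end{thm}

In the references the conclusion is that some $a_i$ lies on a strict subvariety of $\mathbb{P}^q$ of bounded degree, defined over a field of bounded degree, whose height satisfies such a bound. One obtains $G'$ from the Chow form of the union of its conjugates.

\medskip
\noindent\emph{Parameters.} We choose, in this order, large integers $R$ and $M$, a small $\eta\in(0,1)$, the indices $\nu_1,\dots,\nu_m$, and a large real number $\Lambda$. Each $\nu_i$ must satisfy finitely many conditions, which depend on $R,M,\eta$ and hold for almost all $\nu$. The ratios $\lambda_{\nu_{i+1}}/\lambda_{\nu_i}$ must also be large. We write a subscript $i$ in place of $\nu_i$. Suppose that, for these indices, a set $B$ as in the proposition contains $(w_1,\dots,w_m)$. Put
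$$D_i=\lfloor\Lambda/\lambda_i\rfloor.$$
The symbol $o(\Lambda)$ refers to $\Lambda\to\infty$ with everything else fixed. It absorbs the heights of $B$ and of the $g_i$. The constants $c_1,c_2,\dots$ and those implied by $O(\cdot)$ are independent of $R$, $M$, $\eta$, the $\nu_i$, $B$ and $\Lambda$. The $s_i$, $g_i$, $u_i$, $Y_i$ and the specializations of the $F_j$ are defined over a number field $L\supset K$ with $[L:\Q]\le c_1$.

From now on $x_i$ is a block of $n$ variables, and $y_i$, $z_i$ are blocks of $r$ variables. Let $y_i'\subset y_i$ be $e$ coordinates as in Lemma \ref{trdeg}.

\medskip
\noindent\emph{Step 1: the auxiliary polynomial.} We look for a non-zero $P\in\Z[t_1,\dots,t_m,y_1',\dots,y_m']$ of degree at most $D_i$ in $t_i$ and of total degree at most $M$ in $y'$. Regard it as a polynomial in $t$ and $y$, and expand
\begin{equation}\label{expansion}
P\big(t(x_1),\dots,t(x_m),\Psi(x_1)z_1,\dots,\Psi(x_m)z_m\big)=\sum_\alpha P_\alpha(z)\,x_1^{\alpha_1}\cdots x_m^{\alpha_m}.
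\end{equation}
We require that the sum of the terms with $|\alpha_i|<RD_i$ for all $i$ vanish on $Y_1\times\dots\times Y_m\times B$.

To ensure this, replace each $x_i^{\alpha_i}$ by its remainder on division by the specializations at $\nu_i$ of the monic polynomials $F_j$. The remainder has bounded degree in $x_i$ and degree $O(RD_i)$ in $t_i$. Its coefficients are integer polynomials in the coefficients of the $F_j$, of degree $O(RD_i)$ and norm $e^{O(RD_i)}$. Next, express each $P_\alpha(z)$ in a $K$-basis of the polynomial functions of degree at most $M$ on $B$. Such a basis has at most $\delta(M+1)^{me-1}$ elements \cite{Cha}. Setting all resulting coefficients equal to zero gives linear equations over $L$. Their number is at most
$$c_2(M+1)^{me-1}R^{mq}\prod_iD_i^q,$$
whereas $P$ has at least $c_2^{-1}(M+1)^{me}\prod_iD_i^q$ coefficients. We choose $M$, in terms of $R$, so that there are at least $2c_1$ times as many unknowns as equations.

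Let $h_i$ be the height of the tuple of coefficients of the $F_j$, specialized at $\nu_i$. Since the entries of $\Psi$ are G-series over $K$, each equation has height at most
$$C(R,M)\sum_iD_i(1+h_i)+o(\Lambda),$$
where $C(R,M)$ is independent of the $\nu_i$ and of $B$. The $F_j$ are defined over $\K_0$. So we may require $C(R,M)(1+h_i)\le\eta\lambda_i/(2m)$. Siegel's lemma (\cite{BG}, Theorem 2.9.19) now provides a non-zero solution over $\Z$ with
\begin{equation}\label{heightP}
\log\|P\|\le\eta\Lambda.
\end{equation}

\medskip
\noindent\emph{Step 2: vanishing at $(s_1,\dots,s_m)$.} Put
$$\Phi(\tau)=P\big(t(s_1)+\tau_1,\dots,t(s_m)+\tau_m,\ g_1(\tau_1),\dots,g_m(\tau_m)\big)=\sum_\beta\Phi_\beta\tau^\beta\in L[[\tau]].$$
The blocks $\tau_i$ are disjoint, so Lemma \ref{trdeg} gives $\Phi\ne0$. We claim that, for a suitable $R$,
\begin{equation}\label{vanishing}
\Phi_\beta=0\quad\text{whenever }|\beta_i|\le D_i\text{ for all }i.
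\end{equation}

Fix such a $\beta$. By Definition \ref{Gseries}, $\Phi_\beta$ is the value of a polynomial over $\Q$ of degree $O(D_i+M)$ in $u_i$ and of degree at most $M$ in the $g_i$. The logarithms of the norm and of the denominator of this polynomial are at most $\eta\Lambda+O(M\sum D_i)$. We have $h(u_i)=O(\lambda_i)$, and we require $\lambda_i\ge M$. For large $\Lambda$ we get
\begin{equation}\label{heightPhi}
h(\Phi_\beta)\le c_3\Lambda.
\end{equation}

For the upper bound, note that $\log\|u_i\|\le O(\lambda_i)$ by Liouville's inequality. For the same reason, the first $\ell$ coordinates of $s_i$ have modulus at least $e^{-O(\lambda_i)}$. Hence there is $c_4$ such that on the polydisc $\|\tau_i\|\le e^{-c_4\lambda_i}$ the series $x_i(\tau_i)$ converges, its first $\ell$ coordinates do not vanish, and
$$\|x_i(\tau_i)\|\le2e^{-\lambda_i}.$$
As $\Psi(x)x^N$ is a fundamental matrix, on this polydisc we have
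$$g_i(\tau_i)=\Psi(x_i(\tau_i))\,z_i(\tau_i)\qquad\text{with }z_i(\tau_i)\in\cN w_i.$$
The function $z(\tau)$ is holomorphic, bounded and independent of $\Lambda$, and it takes its values in $B$. By Step 1, only terms of (\ref{expansion}) with $|\alpha_i|\ge RD_i$ for some $i$ contribute to $\Phi(\tau)$.

Fix $\rho>0$ such that $\Psi$ is holomorphic near the polydisc $\|x\|\le\rho$ and $\|t(x)\|\le1$ on it. Cauchy's inequality and (\ref{heightP}) give $|P_\alpha(z(\tau))|\le e^{\Lambda+o(\Lambda)}\rho^{-|\alpha|}$, uniformly in $\alpha$ and $\tau$. We require $e^{\lambda_i/2}\ge4/\rho$. The term with index $\alpha$ is then bounded by
$$e^{\Lambda+o(\Lambda)}\,2^{-|\alpha|}\exp\Big(-\frac12\sum_i\lambda_i|\alpha_i|\Big).$$
Summing these terms and applying Cauchy's inequality in $\tau$, we find
$$\log|\Phi_\beta|\le(1+mc_4-R/2)\Lambda+o(\Lambda).$$
If $\Phi_\beta\ne0$, then (\ref{heightPhi}) gives $\log|\Phi_\beta|\ge-c_1c_3\Lambda$. So (\ref{vanishing}) holds for large $\Lambda$ once $R>2(1+mc_4+c_1c_3)$. This choice of $R$ does not depend on $M$.

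\medskip
\noindent\emph{Step 3: a Wronskian.} Let $E$ be the function field of $Y_1\times\dots\times Y_m$ over $L$. We have $[E:\Q(t)]\le c_5$ for an integer $c_5$. The local ring at $(s_1,\dots,s_m)$ embeds in $L[[\tau]]$. The partial derivatives with respect to the variables $t$ extend to commuting derivations $\mathcal{D}$ of $E[y]$, by letting $y_i$ satisfy the differential equation of the flat sections on $Y_i$. They preserve the space of polynomials of degree at most $M$ in $y$. Let $b=\binom{M+mr}{M}$ be its dimension.

The $E$-span of the $\mathcal{D}^\beta P$ with $|\beta|\le j$ grows strictly with $j$ until it stabilizes. So the span of all $\mathcal{D}^\beta P$ has a basis $P_a=\mathcal{D}^{\beta^{(a)}}P$, $1\le a\le\kappa$, with $\kappa\le b$ and $|\beta^{(a)}|<b$. Write the $P_a$ in the basis of monomials in $y$, and let $W\in E$ be a non-zero $\kappa\times\kappa$ minor. We claim that
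\begin{equation}\label{ideal}
W\in\mathfrak{a}:=\sum_i(\tau_i)^{D_i-b}\subset L[[\tau]].
\end{equation}

The substitution $y_i=\Xi_i(\tau_i)z_i$ is invertible over $L[[\tau]]$ and turns $\mathcal{D}$ into $\partial/\partial\tau$. Write
$$P=\sum_j\phi_j(\tau)\,p_j(z),$$
where the $\phi_j\in L[[\tau]]$ and the $p_j\in L[z]$ are both linearly independent over $L$. The $\phi_j$ have a non-zero generalized Wronskian, so the number of terms is $\kappa$. Setting $z_i=g_i$ shows that $\Phi$ is an $L$-linear combination of the $\phi_j$. Since $\Phi\ne0$, we may take $\phi_1=\Phi$. Now
$$P_1\wedge\dots\wedge P_\kappa=\det\big(\partial^{\beta^{(a)}}\phi_j\big)\;p_1\wedge\dots\wedge p_\kappa.$$
Thus $W$ is a multiple of this determinant in $L[[\tau]]$. Its entries with $j=1$ lie in $\mathfrak{a}$ by (\ref{vanishing}), which proves (\ref{ideal}).

By the Leibniz rule, $W=\sum_jW_jv_j$, where the $v_j\in E$ belong to a finite list independent of $\Lambda$. Each $W_j\in\Z[t]$ is a product of at most $b$ derivatives, of order less than $b$, of the coefficients of $P\in\Z[t][y]$. Multiplying $W$ by a fixed non-zero element of $\Z[t]$, we may assume that the $v_j$ are integral over $\Z[t]$. Put
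$$G=\mathrm{Norm}_{E/\Q(t)}(W)\in\Z[t]\setminus\{0\}.$$
The characteristic polynomial of $W$ shows that $G\in W\cdot\Z[t,W]$, so $G\in\mathfrak{a}$. Moreover, $G$ is a form of degree at most $c_5$ in the $W_j$, whose coefficients come from a finite subset of $\Z[t]$ independent of $\Lambda$. Put $b'=2bc_5$. For large $\Lambda$ we obtain
$$\deg_{t_i}G\le b'D_i,\qquad\log\|G\|\le b'\eta\Lambda,$$
and $G$ has index at least $1/(2b')$ at $(t(s_1),\dots,t(s_m))$ with respect to $(b'D_1,\dots,b'D_m)$.

\medskip
\noindent\emph{Step 4: conclusion.} Let $\gamma$ be given by Theorem \ref{product} for $\sigma=1/(2b')$, and let $\eta_0$ be given by Lemma \ref{gap}. Both depend on $M$, but not on $\eta$. Choose $\eta<\eta_0/(4\gamma)$. Choose the $\nu_i$ to satisfy all conditions above and the conclusion of Lemma \ref{gap}, with $\lambda_1\ge m/\eta$ and $\lambda_{i+1}\ge2\gamma\lambda_i$. None of these conditions involves $B$. For large $\Lambda$, Theorem \ref{product} yields an $i$ and a non-zero $G'\in\Z[t_i]$ of degree at most $\gamma$ which vanishes at $t(s_i)$ and satisfies
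$$\log\|G'\|\le\gamma\,\frac{\eta\Lambda+D_1+\dots+D_m}{D_i}\le4\gamma\eta\lambda_i<\eta_0\lambda_i.$$
This contradicts Lemma \ref{gap}. Proposition \ref{indep} and Theorem \ref{linear} are proved. \qed

\section{Applications}

All applications go through the following consequence of Theorem \ref{linear}.

\begin{prop}\label{hodge}
In a chart, let $(s_\nu)$ be approximating and generic in $Z$, where $\ell=0$ or $Z=S$. Let $\mathbb{T}=\V^{\otimes a}\otimes\V^{\vee\otimes b}$ and $p\in\Z$. Let $\alpha_\nu\in\mathbb{T}_{s_\nu}\otimes\Qb$ lie in $F^p$ and have bounded degree with respect to the Betti $\Q$-structure. Then for all large $\nu$, the intersection $H_Z\alpha_\nu\cap F^p$ has codimension at most $\ell$ in $H_Z\alpha_\nu$.
\end{prop}
\begin{proof}
Let $\mathcal{T}$ be the de Rham bundle of $\mathbb{T}$, and let $T$ be the $\Q$-vector space of multivalued sections of $\mathbb{T}$ near $0$. A choice of logarithms identifies $\mathbb{T}_{s_\nu}$ with $T$. Let $\omega_{\nu,1},\dots,\omega_{\nu,k}$ be a basis, defined over $K(s_\nu)$, of the annihilator of $F^p$ in $\mathcal{T}^\vee_{s_\nu}$. Put
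$$\cE=(T\otimes_\Q\mathcal{T}^\vee)^{\oplus k},\qquad g_\nu=(\alpha_\nu\otimes\omega_{\nu,j})_{1\le j\le k},$$
where $T$ carries the trivial connection. The $g_\nu$ have bounded degree. The period pairing defines a linear map from the multivalued flat sections of $\cE$ to $\C^k$. Let $\Pi$ be its kernel. For $\gamma\in H_Z(\C)$ we have $\gamma g_\nu\in\Pi_\nu$ if and only if $\gamma^{-1}\alpha_\nu\in F^p$. The codimension in Theorem \ref{linear} and the one in the proposition are both equal to the codimension of the set of these $\gamma$ in $H_Z(\C)$.
\end{proof}

\subsection{Mumford-Tate groups}

We return to the setting of the introduction. By Northcott's theorem, each neighborhood of $c$ contains all but finitely many points of $\Sigma=\Sigma(c,d,\varepsilon)$.

\begin{thm}\label{main}
The set of subgroups $\{G_s \;:\; s\in\Sigma\}$ of $GL(\V_c)$ is finite. Moreover, there are finitely many special subvarieties through $c$ such that all but finitely many $s\in\Sigma$ lie on an analytic branch at $c$ of one of them whose generic Mumford-Tate group is $G_s$. For these $s$ we have $G_c\subset G_s$.
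\end{thm}
\begin{proof}
We reduce the first assertion to a chart with $\ell=0$. Let $\bar S$ be the projective closure of $S$, and $n=\dim S$. A general linear projection $\pi:\bar S\to\mathbb{P}^n$ over $\Qb$ is finite. By Bertini's theorem, its fiber through $c$ is reduced and contained in $S$. So $\pi$ is finite \'etale over an affine neighborhood $U$ of $\pi(c)$ with $\pi^{-1}(U)\subset S$, and $\pi\circ f$ is smooth and projective over $U$. Near $c$, the variation $\V$ is a direct summand of $\pi^*\pi_*\V$. Hence $G_s$ is the image of the Mumford-Tate group of $\pi_*\V$ at $\pi(s)$ under restriction to a fixed summand. Choose coordinates with $\pi(c)=0$. Then $\pi$ maps any sequence of distinct points of $\Sigma$, apart from finitely many terms, to an approximating sequence.

It thus suffices to rule out an approximating sequence $(s_\nu)$, in a chart with $\ell=0$, whose groups $G_{s_\nu}$ are pairwise distinct. We may assume that it is generic in some $Z$. Apply Proposition \ref{hodge} to Hodge projectors $\alpha_\nu\in\mathrm{End}(\mathrm{End}(\V_{s_\nu}))$ onto the Lie algebras of the $G_{s_\nu}$. For large $\nu$ we get $H_Z\alpha_\nu\subset F^0$, and hence $G_{s_\nu}=G_Z$ by Lemma \ref{generic}. But $Z$ has finitely many branches at $0$, and each branch determines a single subgroup $G_Z$ of $GL(\V_0)$. This is a contradiction.

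Now let $G$ be a group which occurs for infinitely many $s\in\Sigma$. The set $\{z\in\Delta : G_z\subset G\}$ is the locus where finitely many tensors are Hodge. It is therefore closed and analytic, and it contains $c$. Near $c$ it is a finite union of irreducible analytic sets passing through $c$. By Cattani-Deligne-Kaplan \cite{CDK}, each is a branch of a special subvariety. All but finitely many $s\in\Sigma$ with $G_s=G$ lie on such a branch. The generic Mumford-Tate group of that branch lies between $G_s$ and $G$, so it equals $G_s$.
\end{proof}

\subsection{Absolute Hodge cycles}

\begin{thm}\label{principleB}
Suppose that all Hodge cycles on the powers of $X_c$ are absolute Hodge (respectively dR-absolute Hodge, respectively motivated). Then the same holds for $X_s$, for all but finitely many $s\in\Sigma$. The special subvarieties of Theorem \ref{main} are then dR-absolutely special.
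\end{thm}
\begin{proof}
Let $Z$ be one of these special subvarieties, with a chosen branch at $c$. Since $H_Z\subset G_Z$, the tensors fixed by $G_Z$ extend to global sections over a connected finite \'etale cover of a resolution of $Z$. At a point above $c$ these sections are Hodge cycles, so they have the assumed property. They then have it at every point, by Principle B (\cite{Del82}, Theorem 2.12, whose proof also gives the de Rham version) or by Andr\'e's deformation theorem (\cite{And96}, Th\'eor\`eme 0.5). If $s$ lies on the branch and $G_s=G_Z$, these sections account for all Hodge tensors at $s$. This proves the first claim.

In each of the three cases the sections are dR-absolute Hodge. So $G_Z$ equals the group $G_Z^{AH}$ fixing the generic dR-absolute Hodge tensors. If $Z'\supset Z$ is closed and irreducible with $G_{Z'}^{AH}=G_Z^{AH}$, then $G_Z\subset G_{Z'}\subset G_{Z'}^{AH}=G_Z$. As $Z$ is special, $Z'=Z$. Thus $Z$ is dR-absolutely special in the sense of \cite{Kre21}.
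\end{proof}

\begin{cor}\label{fermat}
Let $k\ge1$, $D\ge2$ and $\varepsilon>0$. There is $N_0$ with the following property. For every integer $N\ge N_0$ and every form $G\in\Z[x_0,\dots,x_{k+1}]$ of degree $D$ with coefficients of absolute value at most $N^{1-\varepsilon}$, the hypersurface $N\sum x_i^D+G=0$ is smooth, and all Hodge cycles on its powers are motivated and absolute Hodge.
\end{cor}
\begin{proof}
Let $S$ be the space of smooth hypersurfaces and $c$ the Fermat point. The motive of $X_c$ lies in the tensor category generated by curves \cite{SK}. So the Hodge cycles on its powers are motivated and absolute Hodge (\cite{And96}, Th\'eor\`eme 0.6.2, and \cite{Del82}, Theorem 2.11). The point $s$ defined by $(N,G)$ satisfies $H(s)\le2N$ and $\mathrm{dist}(s,c)=O(N^{-\varepsilon})$. For large $N$ it therefore lies in $\Sigma(c,1,\varepsilon/2)$. It also avoids the finitely many exceptions of Theorem \ref{principleB}, since these are different from $c$.
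\end{proof}

\subsection{$\Qb$-bialgebraic points}

A point $s\in S(\Qb)$ whose Hodge filtration is defined over $\Qb$ with respect to the Betti structure is expected to have complex multiplication; compare the conjecture on $\Qb$-bialgebraic subvarieties in \cite{Kre21}. In bounded degree, such points cannot approach $c$ quickly, except inside a fiber of the period map.

\begin{thm}\label{bialg}
Consider the points $s\in\Sigma$ for which the filtration $F_s^\bullet$ of $\V_c\otimes\C$ is defined over a number field of degree at most $d$. All but finitely many of them satisfy $F_s^\bullet=F_c^\bullet$.
\end{thm}
\begin{proof}
Suppose there are infinitely many exceptions. As in the proof of Theorem \ref{main}, we pass to a chart with $\ell=0$ and to an approximating sequence of exceptions which is generic in some $Z$. The connected group $H_Z$ preserves the local summand $\V$ of $\pi_*\V$. Apply Proposition \ref{hodge} to the members of a basis of bounded degree of each $F^p_{s_\nu}$. For large $\nu$, the group $H_Z$ stabilizes $F^\bullet_{s_\nu}$. The filtrations along the branch of $Z$ through $s_\nu$ lie in one $H_Z$-orbit, so they are constant. By continuity $F^\bullet_{s_\nu}=F_c^\bullet$, a contradiction.
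\end{proof}

\subsection{Families over a torus}

\begin{thm}\label{torus}
Let $S$ be open in $\mathbb{G}_m^n$ and let $\mathbb{W}=R^{2p}_{prim}f_*^{an}\Q$. Suppose that $H_S$ acts on $\mathbb{W}$ through the full special orthogonal group and that $F^{p+1}\mathbb{W}$ has rank greater than $n$. Then there is a finite set $\mathcal{C}$ of non-trivial characters of $\mathbb{G}_m^n$ with the following property. For all $d$ and $\varepsilon>0$, the set of $s\in S(\Qb)$ of degree at most $d$ such that $|\log|\chi(s)||\ge\varepsilon h(s)$ for all $\chi\in\mathcal{C}$, and such that $\mathbb{W}_s$ has a non-zero Hodge class, is not Zariski dense.
\end{thm}
\begin{proof}
We may assume that $S$ is the complement of the zero set of a Laurent polynomial. Choose a smooth complete fan refining the normal fan of its Newton polytope. Each maximal cone determines a basis $x_1,\dots,x_n$ of the character group. In these coordinates
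$$S=\{x_1\cdots x_n\,Q(x)\ne0\}$$
for a polynomial $Q$ with $Q(0)\ne0$. Let $\mathcal{C}$ be the union of these bases. Since the fan is complete, each $s$ satisfies $\|x(s)\|\le1$ for one of the cones. For the points in question we then have $\|x(s)\|\le e^{-\varepsilon h(s)}$.

Suppose these points are Zariski dense. Then one of the cones carries a sequence of them which is generic in $S$, and its heights tend to infinity. Replace the $x_j$ by roots of a fixed order to make the local monodromy unipotent. We obtain a chart with $\ell=n$, a generic approximating sequence $(s_\nu)$, and non-zero Hodge classes $\alpha_\nu\in\mathbb{W}_{s_\nu}$. The polarization is non-zero on $\alpha_\nu$, so $H_S\alpha_\nu$ is an affine quadric not containing $0$. It meets $F^p\mathbb{W}_{s_\nu}$ in a hypersurface of that subspace. This intersection has codimension $\mathrm{rk}\,F^{p+1}\mathbb{W}>n$ in $H_S\alpha_\nu$, contradicting Proposition \ref{hodge}.
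\end{proof}

\begin{cor}\label{hyp}
Let $p\ge2$ and let $D$ be large in terms of $p$. Theorem \ref{torus} applies to the family of smooth hypersurfaces of degree $D$ in $\mathbb{P}^{2p+1}$, parametrized by the forms whose coefficients are all non-zero. For each $\varepsilon>0$, the Hodge conjecture therefore holds for all such hypersurfaces with integer coefficient vector $a$ satisfying
$$\big|\log|\chi(a)|\big|\ge\varepsilon\log\|a\|\qquad(\chi\in\mathcal{C}),$$
outside a strict Zariski closed subset.
\end{cor}
\begin{proof}
The monodromy hypothesis holds by \cite{Bea}. The base has dimension $n\sim D^{2p+1}/(2p+1)!$ as $D\to\infty$. By Griffiths' description of the cohomology, $h^{p+1,p-1}$ is the number of monomials of degree $pD-2p-2$ in $2p+2$ variables with all exponents at most $D-2$. This is asymptotic to $D^{2p+1}$ times the volume of
$$\Big\{y\in[0,1]^{2p+1} \;:\; p-1\le\sum y_j\le p\Big\}.$$
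That volume is an Eulerian number divided by $(2p+1)!$, and the Eulerian number exceeds $1$ for $p\ge2$. So $\mathrm{rk}\,F^{p+1}\mathbb{W}>n$ for large $D$. Finally, on a smooth hypersurface with no primitive Hodge class in the middle degree, every Hodge class is a multiple of a power of the hyperplane class.
\end{proof}

\end{document}
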